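\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\aff}{aff}
\DeclareMathOperator{\lin}{lin}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Flt}{Flt}

\title{Uniform multi-stage degenerations of polarized toric varieties}
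\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14M25, 14D06, 52B20, 11T23}

\begin{document}

\begin{abstract}
We prove that a fixed power of the polarization, depending only on the dimension, suffices to break any polarized toric variety into linear spaces by successive projective toric degenerations. The number of stages is at most quadratic in the dimension. This is a uniform, multi-stage version of the Knudsen--Mumford--Waterman theorem. As an application, a general hypersurface in this power of the polarization is ordinary in every characteristic.
\end{abstract}

\maketitle

\section{Introduction}

In~\cite{KKMS}, a convex piecewise affine function on a lattice polytope is used to degenerate the corresponding polarized toric variety into a union of simpler ones. Gubler~\cite{Gub13} carries toric degenerations over to arbitrary rank-$1$ valuation rings. Foster and Ranganathan~\cite{FR} carry them over to finite rank, where the components of one special fiber degenerate again at the next stage.

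The most useful degenerations are those whose pieces are linear spaces, since they reduce questions about hypersurfaces to questions about hyperplanes. They are used in this way to study Newton polygons of zeta functions~\cite{Wan08}, and by Maulik and Ranganathan to study Gromov--Witten classes (see~\cite[Corollary 1.3]{CP26}). In general they exist only after the polarization is replaced by a power, and the classical construction needs a power that depends on the variety.

We show here that if the components are allowed to degenerate separately, in boundedly many stages, then a single power works for all toric varieties of a given dimension, however singular.

\subsection{Degenerations in a single stage}
Let $M$ be a lattice of rank $d$. For a $d$-dimensional lattice polytope $P\subset M_\RR$, let $(X_P,L_P)$ denote the associated polarized toric variety. A subdivision of $P$ is \emph{regular} if its maximal cells are the maximal domains of linearity of a convex piecewise affine function. A lattice simplex is \emph{unimodular} if its vertices form an affine basis of $M$, so that its polarized toric variety is $(\PP^d,\mathscr O(1))$.

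\begin{theorem}[Knudsen--Mumford--Waterman]\label{thm:KMW}
For every lattice polytope $P$ there is an integer $c(P)\ge1$ such that $mP$ has a regular triangulation into unimodular simplices for every positive multiple $m$ of $c(P)$.
\end{theorem}

See~\cite[Chapter III]{KKMS} and~\cite[Section 4]{HPPS}. The effective bound of~\cite{HPPS} is doubly exponential in the volume of $P$. It has long been asked whether the dependence on $P$ can be reduced to a dependence on $d$; see for instance~\cite[Problem 2.13]{Stu97}. The closest results in the literature all give up regularity. Kantor and Sarkaria~\cite{KS03} triangulate $4P$ when $d=3$, and Santos and Ziegler~\cite{SZ13} treat further factors in that dimension. Bruns and Gubeladze~\cite{BG02} show that $mP$ is covered by overlapping unimodular simplices once $m$ is large in terms of $d$. Liu~\cite{Liu} triangulates $mP$ for all $m$ large in terms of $P$. A cover or a nonregular triangulation of $mP$ does not give a degeneration of $(X_P,L_P^{m})$.

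\subsection{Degenerations in several stages}\label{sub:stages}
A \emph{staged subdivision} of depth $0$ of a polytope $P$ consists of $P$ alone. One of depth $n$ consists of a regular subdivision of $P$ together with a staged subdivision of depth $n-1$ of each maximal cell. The polytopes obtained at the last stage are its \emph{leaves}. Trivial subdivisions are allowed, so the depth can always be increased. Different cells are subdivided independently of one another. The leaves therefore cover $P$ and have disjoint interiors, but need not meet face to face. The face-to-face notion is studied by Jaume and Rote~\cite{JR16} under the name \emph{recursively-regular}.

For the geometric counterpart, let $R$ be a valuation ring of rank $n$, with fraction field $K$ and primes $\mathfrak p_0\supset\dots\supset\mathfrak p_n=0$. As in~\cite{FR}, put $R_i=R_{\mathfrak p_i}$ and $\widetilde K_i=R_i/\mathfrak p_i$. Then $O_i=R_{i-1}/\mathfrak p_i$ is a rank-$1$ valuation ring with fraction field $\widetilde K_i$ and residue field $\widetilde K_{i-1}$. A \emph{staged degeneration along $R$} of a polarized toric $K$-variety consists of a flat projective polarized toric model over $O_n$, then such a model over $O_{n-1}$ of each component of its special fiber, and so on down to $O_1$. Its \emph{final pieces} are the polarized components of the last special fibers.

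\subsection{A uniform power of the polarization}
Our result is the following. The terms in part (iii) are recalled in Section~\ref{sub:ordinary}.

\begin{maintheorem}
For every $d\ge1$ there is an integer $c_d\ge1$ with the following property. Let $P$ be any $d$-dimensional lattice polytope, let $m$ be a positive multiple of $c_d$, and put $n=(d^2+7d+2)/2$.
\begin{itemize}
\item[\bf(i)] The polytope $mP$ has a staged subdivision of depth $n$ into lattice polytopes, all of whose leaves are unimodular simplices.
\smallskip
\item[\bf(ii)] Along every valuation ring of rank $n$, the pair $(X_P,L_P^{m})$ has a staged degeneration in which all special fibers are reduced and every final piece is $(\PP^d,\mathscr O(1))$.
\smallskip
\item[\bf(iii)] For every prime $p$, a general Laurent polynomial over $\overline\FF_p$ with Newton polytope $mP$ is nondegenerate and ordinary.
\end{itemize}
\end{maintheorem}

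\begin{remark}\label{rem:principle}
Part (i) gives an induction principle. Suppose that a property of lattice $d$-polytopes holds for unimodular simplices, and holds for a polytope whenever it holds for the maximal cells of some regular lattice subdivision. Then it holds for $c_dP$, for every $P$.

Part (iii) is an instance. Illusie~\cite{Ill90} proved generic ordinarity for hypersurfaces in projective space. Wan showed that it fails for some polytopes, and that it follows from the existence of a regular unimodular triangulation~\cite{Wan93,Wan08}. Combined with Theorem~\ref{thm:KMW}, this gives (iii) with a factor depending on $P$. Our factor depends on neither $P$ nor $p$.
\end{remark}

\begin{remark}
The proof of Theorem~\ref{thm:KMW} lowers the volumes of simplices in a number of rounds that depends on $P$. We instead raise the number of independent directions in which the cells have bounded lattice width, and this can happen only $d$ times. Each new direction comes from the flatness theorem, applied in a quotient lattice. The main point is Lemma~\ref{lem:cushion}. It lifts a Delaunay subdivision from that quotient, in such a way that every leftover cell has the same form as the original one and a smaller numerical invariant.

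Two ingredients are adapted from earlier work. The subdivision of the base in Lemma~\ref{lem:prepare} is the polyhedral form of equidimensional reduction, due to Abramovich and Karu~\cite{AK00}. Cutting along a middle fiber is used in dimension three in~\cite{KS03,SZ13}.
\end{remark}

\subsection{Limitations}
The Main Theorem does not produce a triangulation, so it does not answer the question of~\cite{Stu97} as posed. The degenerations of two components need not agree along their intersection, and we do not claim that they assemble into a single $R$-scheme of the kind constructed in~\cite{FR}. The constant $c_d$ is effective but very large, and we treat only its multiples. For smooth $X_P$ one may hope that no power is needed; see~\cite{CP26,HH26} for recent evidence. Our method does not address this.

\section{Thin polytopes}\label{sec:thin}

\subsection{Conventions}
All polytopes and piecewise affine functions are rational. We write $\lin F$ for the linear space parallel to a polytope $F$. For a linear form $y$, we write $F^y$ for the face of $F$ on which $y$ is maximal, so that $(F+G)^y=F^y+G^y$. The \emph{width} of $y$ on $F$ is $\max_Fy-\min_Fy$.

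A polytope \emph{has denominator $N$} if its vertices lie in $\frac1NM$; we do not ask that $N$ be minimal. In a staged subdivision, every vertex of a cell is a vertex of some leaf. Hence if the leaves have denominator $N$, so do all the cells.

Assigning heights to a finite list of points and projecting the lower convex hull gives a regular subdivision of their convex hull. Every regular subdivision is refined by a regular triangulation with the same vertices. We also use Khinchine's flatness theorem, for which see~\cite{KL88}.

\begin{theorem}[Flatness]\label{thm:flat}
There is a constant $\Flt(d)$ with the following property. If $1\le r\le d$ and $D\subset\RR^r$ is a lattice polytope whose interior in $\RR^r$ contains no lattice point, then some nonzero integral linear form has width at most $\Flt(d)$ on $D$.
\end{theorem}

\subsection{Directions of bounded width}

\begin{definition}
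A $d$-dimensional polytope is \emph{$(k,N)$-thin} if it has denominator $N$ and there are $k$ linearly independent forms in $M^\vee$, each of width at most $N$ on it.
\end{definition}

This property persists when $N$ is replaced by a multiple. Every lattice polytope is $(0,1)$-thin. At the other extreme, there are only finitely many shapes.

\begin{lemma}\label{lem:finite}
For fixed $d$ and $N$, the lattice polytopes $NP$, with $P$ a $(d,N)$-thin polytope, fall into finitely many classes under affine automorphisms of $M$.
\end{lemma}

\begin{proof}
Translate $NP$ so that one vertex is the origin. The $d$ forms define an injection $\pi:M\to\ZZ^d$, and $\pi(NP)$ is a $d$-dimensional lattice polytope in $[-N^2,N^2]^d$. There are finitely many such polytopes. The vertices of each generate a subgroup of finite index in $\ZZ^d$, and $\pi(M)$ contains this subgroup. So there are finitely many possibilities for the pair $(\pi(M),\pi(NP))$.
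\end{proof}

\section{Polyhedral geometry of cushioned polytopes}\label{sec:cushion}

Throughout this section we fix $0\le k<d$. Our aim is to pass from $k$ directions of bounded width to $k+1$.

\subsection{Cushioned polytopes}

\begin{definition}\label{def:cushion}
Let $0\le e<d-k$. A $d$-dimensional polytope $C$ is \emph{$(e,N)$-cushioned} if it can be written as
\[
C=\conv\big(F_1\cup\dots\cup F_k\cup(\eps F+Q)\big),\qquad F=F_1+\dots+F_k,
\]
in such a way that:
\begin{itemize}
\item[\bf(i)] the polytopes $F_1,\dots,F_k,Q$ have denominator $N$, and $1/\eps$ is a positive integer dividing $N$;
\item[\bf(ii)] there is a linear map $\pi:M\to\ZZ^k$ of rank $k$ that is constant on each of $F_1,\dots,F_k,Q$, and whose coordinates have width at most $N$ on $C$;
\item[\bf(iii)] $\dim F=e$.
\end{itemize}
When $k=0$ we take $F=\{0\}$.
\end{definition}

Since $C$ is $d$-dimensional, the values of $\pi$ on $F_1,\dots,F_k$ and $\eps F+Q$ are the $k+1$ vertices of a simplex. The summand $\eps F$ is the cushion. It leaves room to move points of $Q$, in directions parallel to $F$, to points of bounded denominator.

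\begin{lemma}\label{lem:prepare}
For every $N$ there is an $N'$, depending only on $d$ and $N$, such that every $(k,N)$-thin polytope $P$ has a staged subdivision of depth $3$ in which each leaf is $(e,N')$-cushioned for some $e<d-k$.
\end{lemma}

\begin{proof}
Let $\pi:M\to\ZZ^k$ be given by the $k$ forms. We will take $N'$ to be a multiple of $N$, so we may translate $P$ by a vector in $\frac1NM$ and assume that the origin is a vertex. Then $\pi$ maps the vertices of $P$ into the finite set $A=\frac1N\ZZ^k\cap[-N,N]^k$.

\smallskip
\emph{First stage.} Choose a finite rational hyperplane arrangement in $\RR^k$ for which the convex hull of every subset of $A$ is a union of faces. It cuts out a regular subdivision of the cube $[-N,N]^k$. Refine this to a regular triangulation $\mathcal T$. These choices depend only on $k$ and $N$. For every face $G$ of $P$, the image $\pi(G)$ is a union of simplices of $\mathcal T$.

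Pulling back a convex function for $\mathcal T$ gives a regular subdivision of $P$. Its maximal cells are the polytopes $P\cap\pi^{-1}(\sigma)$, where $\sigma\subset\pi(P)$ is a $k$-simplex of $\mathcal T$. Let $x$ be a vertex of such a cell. Let $G$ be the smallest face of $P$ containing $x$, and let $\tau$ be the smallest face of $\sigma$ containing $\pi(x)$. The cell contains a neighborhood of $x$ in the affine space $\aff G\cap\pi^{-1}(\aff\tau)$, so this space is a point. On the other hand, $\pi(G)$ meets the relative interior of $\tau$, so it contains $\tau$, and the same space maps onto $\aff\tau$. Hence $\tau$ is a vertex, and $\pi$ is injective on $\aff G$.

Choose vertices of $G$ that form an affine basis of $\aff G$. The affine coordinates of $x$ in this basis equal those of the vertex $\pi(x)$ of $\mathcal T$ with respect to an affinely independent subset of $A$. They therefore lie in a finite set of rational numbers depending only on $k$ and $N$. Thus all cells have a common denominator $N_1$ depending only on $d$ and $N$, and we may assume $N\mid N_1$.

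\smallskip
\emph{Second stage.} Triangulate each cell regularly, without new vertices. Let $S$ be one of the resulting $d$-simplices, lying over the simplex $\sigma$ with vertices $b_0,\dots,b_k$. Every vertex of $S$ lies over some $b_j$. The faces $S_j=S\cap\pi^{-1}(b_j)$ are nonempty, and
\[
\ker\pi_\RR=\lin S_0\oplus\dots\oplus\lin S_k .
\]
The fiber of $S$ over the point with barycentric coordinates $(\lambda_0,\dots,\lambda_k)$ is $\sum_j\lambda_jS_j$.

\smallskip
\emph{Third stage.} Let $J=\{j:\dim S_j>0\}$, which is nonempty because $k<d$, and put $\eps=1/|J|$. The convex function $\max_{j\in J}(-\lambda_j)$ induces the stellar subdivision of $\sigma$ at the point $\eps\sum_{j\in J}b_j$. Its pullback subdivides $S$ into the cells
\[
C_i=\conv\Big(\bigcup_{j\ne i}S_j\ \cup\ \eps\sum_{j\in J}S_j\Big),\qquad i\in J .
\]
Fix $i\in J$. Take $F_1,\dots,F_k$ to be the $S_j$ with $j\neq i$, and put $Q=\eps S_i-\eps\sum_{j\notin J}S_j$. The $S_j$ with $j\notin J$ are points, so $\eps F+Q=\eps\sum_{j\in J}S_j$. Moreover $\dim F=d-k-\dim S_i<d-k$. Hence $C_i$ is cushioned with $N'=d!\,N_1$.
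\end{proof}

\subsection{Lifting a Delaunay subdivision}

\begin{lemma}\label{lem:cushion}
For every $N$ there is a multiple $N'$ of $N$, depending only on $d$ and $N$, such that every $(e,N)$-cushioned polytope $C$ has a regular subdivision in which each maximal cell is either $(k+1,N')$-thin or $(e',N')$-cushioned for some $e'<e$.
\end{lemma}

\begin{proof}
We use the notation of Definition~\ref{def:cushion}. Put $W=\ker\pi_\RR$ and $V=\lin F$, so that $V\subsetneq W$. Let $\rho:M_\RR\to M_\RR/V$ be the projection and let $\overline M=\rho(M)$. We use half of the cushion now and keep the other half for later stages. Accordingly, put
\[
Q'=Q+\tfrac\eps2F,\qquad\text{so that}\qquad \eps F+Q=\tfrac\eps2F+Q'.
\]
The image $\rho(\frac\eps2F)$ is a single point $z_0$, and $\rho(Q')=\rho(Q)+z_0$. Put $N_1=2\cdot d!\cdot N^2$ and
\[
\Lambda=\rho(Q)\cap\tfrac1N\overline M .
\]
This finite set contains the vertices of $\rho(Q)$.

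\smallskip
\emph{Step 1: each $z\in\Lambda$ has a lift $a(z)\in Q'\cap\frac1{N_1}M$ with $\rho(a(z))=z+z_0$.}
If $e=0$, take $a(z)=z+z_0$. Otherwise, choose affinely independent vertices $f_0,\dots,f_e$ of $F$. The vectors $u_j=\frac{\eps}{2e}(f_j-f_0)$ lie in $\frac1{N_1}M$ and form a basis of $V$. Choose $q\in Q$ and $x\in\frac1NM$ with $\rho(q)=\rho(x)=z$, and write $q-x=\sum_jt_ju_j$ with $t_j\in\RR$. Define
\[
a(z)=x+\sum_{j=1}^e\lceil t_j\rceil u_j+\frac\eps2f_0
=q+\frac\eps2\Big(f_0+\sum_{j=1}^e\frac{\lceil t_j\rceil-t_j}{e}\,(f_j-f_0)\Big).
\]
The first expression lies in $\frac1{N_1}M$. The second lies in $q+\frac\eps2F$, because the $e$ coefficients in its sum belong to $[0,1/e)$.

\smallskip
\emph{Step 2: the subdivision.}
Fix a rational positive definite quadratic form $|\cdot|^2$ on $M_\RR/V$. Let $\psi$ be the convex function on $\rho(Q)$ whose graph is the lower hull of the points $(z,|z|^2)$, $z\in\Lambda$. Let $A\subset\frac1{N_1}M$ consist of the lifts $a(z)$ and the vertices of $Q'$. For $a\in A$ put $\omega(a)=\psi(\rho(a)-z_0)$.

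Give height $0$ to each vertex of each $F_j$. Give height $\omega(a)$ to the point $\frac\eps2f+a$, for each vertex $f$ of $F$ and each $a\in A$. (A point may be listed more than once.) These points have convex hull $C$, so they define a regular subdivision of $C$.

Let $C'$ be a maximal cell. For some linear form $y$, it is the convex hull of the listed points at which the height minus $y$ is least. The list consists of $k+1$ groups, one over each vertex of the simplex $\pi(C)$. Since $C'$ is $d$-dimensional, the minimum is attained in every group. Minimizing within each group gives
\begin{equation}\label{eq:cell}
C'=\conv\big(F_1^y\cup\dots\cup F_k^y\cup(\tfrac\eps2F^y+Q'')\big),
\end{equation}
where $Q''$ is the convex hull of those $a\in A$ that minimize $\omega(a)-y(a)$. In particular $C'$ has denominator $N_1$.

If $F^y\ne F$, then \eqref{eq:cell} and the equality $F^y=\sum_jF_j^y$ show that $C'$ is $(e',N_1)$-cushioned, with $e'=\dim F^y<e$. From now on we assume $F^y=F$, and we show that $C'$ has a new direction of bounded width.

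\smallskip
\emph{Step 3: a form of bounded width on $Q''$.}
Since $y$ vanishes on $V$, we have $F_j^y=F_j$ for all $j$, and $y=\bar y\circ\rho$ for a linear form $\bar y$. The set where $\psi-\bar y$ attains its minimum on $\rho(Q)$ is
\[
D=\conv\{z\in\Lambda:\ |z|^2-\bar y(z)\text{ is minimal over }\Lambda\}.
\]
Up to an additive constant, $\omega(a)-y(a)$ equals $(\psi-\bar y)(\rho(a)-z_0)$. The vertices of $D$ have lifts in $A$, so
\[
\rho(Q'')\subset D+z_0 .
\]
Every point of $D\cap\frac1N\overline M$ belongs to $\Lambda$. By strict convexity of $|z|^2-\bar y(z)$, such a point must be a vertex of $D$.

The polytope $D$ lies in a translate of the nonzero space $W/V$, whose lattice is $\overline M\cap(W/V)=(M\cap W)/(M\cap V)$. Apply Theorem~\ref{thm:flat} to a lattice translate of $ND$ in this space. We obtain a nonzero integral form on $M\cap W$ that vanishes on $V$. Since $M\cap W$ is a direct summand of $M$, it extends to a form $h\in M^\vee$. This form is nonzero on $W$, is constant on each $F_j$, and has width at most $\Flt(d)$ on $T=\frac\eps2F+Q''$.

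\smallskip
\emph{Step 4: correcting the form.}
If $k=0$, put $h'=h$. Otherwise choose a vertex $x_0$ of $T$ and a vertex $x_j$ of each $F_j$. The matrix with columns $N_1\pi(x_j-x_0)$, $1\le j\le k$, is integral and nonsingular, and its entries are at most $N_1N$ in absolute value. The absolute value $\delta$ of its determinant therefore satisfies $1\le\delta\le d!\,(N_1N)^d$.

Let $\eta$ be the linear form on $\QQ^k$ with $\eta(\pi(x_j-x_0))=h(x_j-x_0)$ for all $j$. The numbers $N_1h(x_j-x_0)$ are integers, so $\delta\eta$ is integral by Cramer's rule. Put
\[
h'=\delta\,(h-\eta\circ\pi)\in M^\vee .
\]
On each $F_j$ this form is constant and equal to $h'(x_0)$. On $T$ it differs from $\delta h$ by a constant. Its width on $C'$ is thus at most $\delta\Flt(d)$.

In either case $h'$ is nonzero on $W$, so it is independent of the coordinates of $\pi$. Those have width at most $N$ on $C'\subset C$. Hence any multiple $N'$ of $N_1$ with $N'\ge d!\,(N_1N)^d\Flt(d)$ has the required property.
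\end{proof}

\subsection{Staged subdivisions with bounded denominators}

\begin{proposition}\label{prop:step}
For every $N$ there is an $N'$, depending only on $d$ and $N$, such that every $(k,N)$-thin polytope has a staged subdivision of depth $d-k+3$ whose leaves are $(k+1,N')$-thin.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:prepare}. Then apply Lemma~\ref{lem:cushion} repeatedly to the cushioned cells, leaving the thin cells that it produces unchanged. The invariant $e$ is at most $d-k-1$ to begin with and drops at every application. After $d-k$ applications only thin cells remain.
\end{proof}

\begin{proof}[Proof of part {\bf(i)} of the Main Theorem]
The polytope $P$ is $(0,1)$-thin. Apply Proposition~\ref{prop:step} for $k=0,\dots,d-1$ in turn. This gives a staged subdivision of $P$ of depth
\[
\sum_{k=0}^{d-1}(d-k+3)=n-1,
\]
whose leaves are $(d,N)$-thin for an integer $N$ depending only on $d$. By Lemma~\ref{lem:finite}, there is a finite list of lattice polytopes $P_1,\dots,P_r$, depending only on $d$, such that the $N$-th dilate of every leaf is equivalent to one of them. With $c(\cdot)$ as in Theorem~\ref{thm:KMW}, put
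\[
c_d=N\cdot\operatorname{lcm}\big(c(P_1),\dots,c(P_r)\big).
\]
Dilate the staged subdivision by a multiple $m$ of $c_d$. All of its cells become lattice polytopes, and each leaf acquires a regular unimodular triangulation. These triangulations form the last stage.
\end{proof}

\begin{example}[Dimension three]
Here the construction reduces to one familiar from~\cite{KS03,SZ13}, and a dilation factor of $2$ suffices in part (i), with three stages. First triangulate $P$ regularly using all of its lattice points. By White's theorem~\cite{Whi64}, each tetrahedron is equivalent to
\[
\conv\big(E_0\times\{0\}\cup E_1\times\{1\}\big),\qquad E_0=[0,(1,0)],\quad E_1=[0,(a,b)],\quad b\geq1 .
\]
Next, cut its double at height $1$. The lower half is $\conv(2E_0\times\{0\}\cup(E_0+E_1)\times\{1\})$, and the upper half has the same form in other coordinates.

The summand $E_0$ is a cushion: because of it, the parallelogram $E_0+E_1$ has a lattice point on each of the lines $x_2=0,1,\dots,b$. Lift the lattice points of the lower half by $x_2^2$, and refine to a regular triangulation using all of them. Each tetrahedron either joins a point of $2E_0$ to an empty triangle, or joins a unit segment of $2E_0$ to a segment along which $x_2$ changes by $1$. Both kinds are unimodular. In contrast, the double of a lattice tetrahedron need not have any unimodular triangulation~\cite{KS03}.
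\end{example}

\section{Models associated to staged subdivisions}\label{sec:models}

For a lattice polytope $\Delta\subset M_\RR$, let $S_\Delta$ be the monoid of lattice points in the cone over $\Delta\times\{1\}$. Let $w(u)$ denote the last coordinate of $u\in S_\Delta$.

A regular lattice subdivision of $\Delta$ is induced by a convex function whose affine pieces are integral, after rescaling. We extend this function homogeneously to a function $\varphi:S_\Delta\to\ZZ$. Then
\begin{equation}\label{eq:subadditive}
\varphi(u_1+\dots+u_l)\le\varphi(u_1)+\dots+\varphi(u_l),
\end{equation}
with equality if and only if all the $u_i$ lie in the cone over a single cell.

\subsection{Polarized models}
We recall Mumford's construction. A lattice polytope $\Delta$ is \emph{normal} if $S_\Delta$ is generated in degree $1$.

\begin{lemma}\label{lem:model}
Let $O$ be a valuation ring that is not a field. Suppose that $\Delta$ has a regular lattice subdivision with normal maximal cells $\Delta_1,\dots,\Delta_r$. Then $(X_\Delta,L_\Delta)$ has a flat projective polarized toric model over $O$ whose special fiber is reduced, with polarized components $(X_{\Delta_i},L_{\Delta_i})$.
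\end{lemma}

\begin{proof}
Choose a nonzero element $\varpi$ of the maximal ideal, and put
\[
B=\bigoplus_{u\in S_\Delta}O\cdot\varpi^{\varphi(u)}\chi^u .
\]
By \eqref{eq:subadditive} this is an $O$-algebra, graded by $w$. It is free over $O$, and it is generated in degree $1$ because the cells are normal. The generic fiber of $(\Proj B,\mathscr O(1))$ is $(X_\Delta,L_\Delta)$.

Let $\kappa$ be the residue field. The algebra $B\otimes\kappa$ has a basis $(b_u)$ in which $b_ub_v=b_{u+v}$ if $u$ and $v$ lie over a common cell, and $b_ub_v=0$ otherwise. It surjects onto each domain $\kappa[S_{\Delta_i}]$, and the kernels are incomparable and intersect in zero. The description of the special fiber follows.
\end{proof}

\begin{proof}[Proof of part {\bf(ii)} of the Main Theorem]
Take the staged subdivision of part (i). Every maximal cell at every stage is a union of unimodular simplices, and hence is normal. Apply Lemma~\ref{lem:model} over $O_n$ to the first stage, over $O_{n-1}$ to each subdivision in the second stage, and so on. The final pieces are the polarized toric varieties of the leaves.
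\end{proof}

\subsection{Ordinary hypersurfaces}\label{sub:ordinary}
Let $\Delta$ be a $d$-dimensional lattice polytope, and put $W(j)=\#\{u\in S_\Delta:w(u)=j\}$. The numbers
\[
h_j=\sum_i(-1)^i\binom{d+1}{i}W(j-i),\qquad 0\le j\le d,
\]
form the $h^*$-vector of $\Delta$, and their sum is $d!\vol\Delta$.

Let $f=\sum_{\mu\in\Delta\cap M}a_\mu x^\mu$ be a Laurent polynomial over $\FF_q$, $q=p^r$, with Newton polytope $\Delta$. It is \emph{nondegenerate} if its restriction to each face of $\Delta$ defines a smooth, possibly empty, hypersurface in the torus. Let $L(T)$ be the $L$-function of the exponential sums of $x_0f$ over $\mathbb G_m^{d+1}$. Its $j$-th sum is $q^j\,\#\{f=0\}(\FF_{q^j})-(q^j-1)^d$, so $L(T)$ carries the same information as the zeta function of the hypersurface.

For nondegenerate $f$, Adolphson and Sperber~\cite{AS89} show that $L(T)^{(-1)^d}$ is a polynomial of degree $d!\vol\Delta$. One calls $f$ \emph{ordinary} if this polynomial has exactly $h_j$ reciprocal roots of $q$-adic valuation $j$, for each $0\le j\le d$. In other words, its Newton polygon equals its Hodge polygon.

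Write the Artin--Hasse exponential as $E(t)=\sum_ne_nt^n\in\ZZ_{(p)}[[t]]$. Define polynomials $H^\Delta_u$ in the variables $a_\mu$ by
\[
\prod_{\mu\in\Delta\cap M}E\big(a_\mu\chi^{(\mu,1)}\big)=\sum_uH_u^\Delta(a)\,\chi^u,
\]
so that $H^\Delta_u=0$ for $u\notin S_\Delta$. The \emph{Hasse determinants} of $\Delta$ are
\[
\mathcal H_k(\Delta)=\det\big(H^\Delta_{pu-v}\big)_{u,v\in S_\Delta,\ w(u),w(v)\le k}\ \in\ \FF_p[a_\mu].
\]
The next two lemmas follow Wan's method~\cite{Wan93,Wan08}; see also Le~\cite{Le13}. We include proofs because we need subdivisions with arbitrary cells.

\begin{lemma}\label{lem:hasse}
\leavevmode
\begin{itemize}
\item[\bf(i)] If $f$ is nondegenerate and $\mathcal H_k(\Delta)(a)\neq0$ for $0\le k\le d$, then $f$ is ordinary.
\item[\bf(ii)] If $\Delta$ is a unimodular simplex, then $\mathcal H_k(\Delta)\ne0$ for all $k$.
\end{itemize}
\end{lemma}

\begin{proof}
We use Dwork's trace formula in the following form~\cite{AS89,Wan93}. Let $\gamma$ be a root of $\sum_it^{p^i}/p^i$ of $p$-adic valuation $1/(p-1)$. Let $\hat a$ be the Teichm\"uller lift of $a$, and consider the infinite matrix
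\[
\mathsf A=\big(\gamma^{(p-1)w(u)}H^\Delta_{pu-v}(\hat a)\big)_{u,v\in S_\Delta}.
\]
Let $\mathsf A_r$ be the ordered product of the $r$ Frobenius conjugates of $\mathsf A$. Then the $j$-th exponential sum is $(q^j-1)^{d+1}\Tr(\mathsf A_r^j)$. Equivalently, the entire function $\mathsf D(T)=\det(1-T\mathsf A_r)$ satisfies
\begin{equation}\label{eq:dwork}
L(T)^{(-1)^d}=\prod_{i=0}^{d+1}\mathsf D(q^iT)^{(-1)^i\binom{d+1}{i}}.
\end{equation}

The coefficient of $T^\nu$ in $\mathsf D$ is $\pm\Tr\bigwedge^\nu\mathsf A_r$. The row of $\bigwedge^\nu\mathsf A$ indexed by a $\nu$-element set $U\subset S_\Delta$ is divisible by $p^{w(U)}$, where $w(U)=\sum_{u\in U}w(u)$. So the $q$-adic Newton polygon of $\mathsf D$ lies on or above the polygon $\Pi$ that has slope $j$ with multiplicity $W(j)$.

For $\nu_k=W(0)+\dots+W(k)$, the unique $\nu_k$-element set of least weight is $U_k=\{u:w(u)\le k\}$. Divide $\bigwedge^{\nu_k}\mathsf A$ by $\gamma^{(p-1)w(U_k)}$ and reduce modulo $\gamma$. Only the row $U_k$ survives, and its diagonal entry is $\mathcal H_k(\Delta)(a)$. The correspondingly normalized trace of $\bigwedge^{\nu_k}\mathsf A_r$ therefore reduces to the norm of $\mathcal H_k(\Delta)(a)$ from $\FF_q$ to $\FF_p$. Hence the Newton polygon of $\mathsf D$ passes through the vertex of $\Pi$ over $\nu_k$ if and only if $\mathcal H_k(\Delta)(a)\ne0$.

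Under the hypothesis of (i), it follows that $\mathsf D$ has exactly $W(j)$ reciprocal roots of valuation $j$ for $0\le j\le d$, and that all others have valuation at least $d+1$. By \eqref{eq:dwork}, the polynomial $L(T)^{(-1)^d}$ has exactly $h_j$ reciprocal roots of valuation $j$ for $0\le j\le d$.

For (ii), take $q=p$ and all $a_\mu=1$. A monomial change of coordinates turns $x_0f$ into $y_0+\dots+y_d$, so every exponential sum equals $(-1)^{d+1}$. Thus $\Tr(\mathsf A^j)=(1-p^j)^{-d-1}$, and $\mathsf D(T)=\prod_{u\in S_\Delta}(1-p^{w(u)}T)$. The Newton polygon of this product is $\Pi$, so no $\mathcal H_k(\Delta)$ vanishes at $a$.
\end{proof}

\begin{lemma}\label{lem:ascend}
Suppose that $\Delta$ has a regular lattice subdivision whose maximal cells $\Delta_i$ all satisfy $\mathcal H_k(\Delta_i)\ne0$. Then $\mathcal H_k(\Delta)\ne0$.
\end{lemma}

\begin{proof}
For a lattice polytope $G$ of any dimension, define $\mathcal H_k^\circ(G)$ like $\mathcal H_k(G)$, but with $u$ and $v$ restricted to the relative interior of the cone over $G$. An empty determinant is $1$.

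Let $\varphi$ be as in \eqref{eq:subadditive}. In the matrix defining $\mathcal H_k(\Delta)$, substitute $t^{\varphi(\mu,1)}a_\mu$ for $a_\mu$, and multiply the $(u,v)$ entry by $t^{\varphi(v)-p\varphi(u)}$. The determinant of the new matrix is a power of $t$ times a substitution of $\mathcal H_k(\Delta)$, so it suffices to show that it is nonzero.

A monomial $\prod a_\mu^{n_\mu}$ in the $(u,v)$ entry satisfies $pu=v+\sum n_\mu(\mu,1)$. Its exponent of $t$ is
\[
\varphi(v)+\sum_\mu n_\mu\varphi(\mu,1)-\varphi(pu)\ \ge\ 0 .
\]
For $u\ne0$, let $G_u$ be the cell whose cone contains $u$ in its relative interior. The exponent vanishes exactly when $v$ and all $(\mu,1)$ with $n_\mu>0$ lie in the cone over $G_u$. So at $t=0$ the entry is $H^{G_u}_{pu-v}$ if $v\in S_{G_u}$, and is zero otherwise. The row $u=0$ has a single nonzero entry, a $1$ on the diagonal. The matrix at $t=0$ is thus block triangular, with determinant
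\[
\prod_G\mathcal H_k^\circ(G),
\]
where $G$ runs over the cells of all dimensions.

The same computation for the trivial subdivision of $\Delta_i$, with $\varphi=0$, shows that $\mathcal H_k(\Delta_i)$ is the product of $\mathcal H_k^\circ(G)$ over the faces $G$ of $\Delta_i$. Every cell is a face of some $\Delta_i$, so every factor in the displayed product is nonzero.
\end{proof}

\begin{proof}[Proof of part {\bf(iii)} of the Main Theorem]
By part (i), Lemma~\ref{lem:hasse}(ii) and Lemma~\ref{lem:ascend}, the polynomial $\prod_{k=0}^d\mathcal H_k(mP)$ is nonzero over $\FF_p$. The polytope $mP$ is normal, so $L_P^m$ is very ample. Bertini's theorem, applied to each torus orbit of $X_P$, shows that a general $f$ is nondegenerate. Lemma~\ref{lem:hasse}(i) now applies on a dense open subset of the space of coefficients.
\end{proof}

\begin{thebibliography}{KKMS73}

\bibitem[AK00]{AK00} D.~Abramovich and K.~Karu, \emph{Weak semistable reduction in characteristic $0$}, Invent. Math. 139 (2000).

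\bibitem[AS89]{AS89} A.~Adolphson and S.~Sperber, \emph{Exponential sums and Newton polyhedra: cohomology and estimates}, Ann. of Math. 130 (1989).

\bibitem[BG02]{BG02} W.~Bruns and J.~Gubeladze, \emph{Unimodular covers of multiples of polytopes}, Doc. Math. 7 (2002).

\bibitem[CP26]{CP26} D.~Corey and S.~Payne, \emph{Quadratic triangulations of smooth reflexive polytopes}, arXiv:2612.09770.

\bibitem[FR15]{FR} T.~Foster and D.~Ranganathan, \emph{Degenerations of toric varieties over valuation rings}, arXiv:1508.04057.

\bibitem[Gub13]{Gub13} W.~Gubler, \emph{A guide to tropicalizations}, Contemp. Math. 589 (2013).

\bibitem[HH26]{HH26} C.~Haase and K.~Huang, \emph{Smooth $3$-polytopes}, arXiv:2612.37894.

\bibitem[HPPS21]{HPPS} C.~Haase, A.~Paffenholz, L.~C. Piechnik and F.~Santos, \emph{Existence of unimodular triangulations -- positive results}, Mem. Amer. Math. Soc. 270 (2021).

\bibitem[Ill90]{Ill90} L.~Illusie, \emph{Ordinarit\'e des intersections compl\`etes g\'en\'erales}, The Grothendieck Festschrift II, Birkh\"auser, 1990.

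\bibitem[JR16]{JR16} R.~Jaume and G.~Rote, \emph{Recursively-regular subdivisions and applications}, J. Comput. Geom. 7 (2016).

\bibitem[KL88]{KL88} R.~Kannan and L.~Lov\'asz, \emph{Covering minima and lattice-point-free convex bodies}, Ann. of Math. 128 (1988).

\bibitem[KS03]{KS03} J.-M. Kantor and K.~S. Sarkaria, \emph{On primitive subdivisions of an elementary tetrahedron}, Pacific J. Math. 211 (2003).

\bibitem[KKMS73]{KKMS} G.~Kempf, F.~Knudsen, D.~Mumford and B.~Saint-Donat, \emph{Toroidal embeddings I}, Lecture Notes in Math. 339, Springer, 1973.

\bibitem[Le13]{Le13} P.~Le, \emph{Regular decomposition of ordinarity in generic exponential sums}, J. Number Theory 133 (2013).

\bibitem[Liu21]{Liu} G.~Liu, \emph{Unimodular triangulations of sufficiently large dilations}, arXiv:2112.04654.

\bibitem[SZ13]{SZ13} F.~Santos and G.~M. Ziegler, \emph{Unimodular triangulations of dilated $3$-polytopes}, Trans. Moscow Math. Soc. 74 (2013).

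\bibitem[Stu97]{Stu97} B.~Sturmfels, \emph{Equations defining toric varieties}, Proc. Sympos. Pure Math. 62 (1997); arXiv:alg-geom/9610018.

\bibitem[Wan93]{Wan93} D.~Wan, \emph{Newton polygons of zeta functions and $L$ functions}, Ann. of Math. 137 (1993).

\bibitem[Wan08]{Wan08} D.~Wan, \emph{Lectures on zeta functions over finite fields}, in Higher-dimensional geometry over finite fields, IOS Press, 2008.

\bibitem[Whi64]{Whi64} G.~K. White, \emph{Lattice tetrahedra}, Canad. J. Math. 16 (1964).

\end{thebibliography}

\end{document}
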